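\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{tm}{Theorem}
\newtheorem{cor}{Corollary}
\newcommand{\bpf}{\noindent {\em Proof.} }
\newcommand{\epf}{\qed \vspace{+10pt}}
\newcommand{\proj}{\mathbf P}
\newcommand{\oh}{{\mathcal{O}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title{Branch divisors and Sylow inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\pagestyle{plain}
\setcounter{section}{-1}
\section{\bf Introduction}

Let $K$ be a complete algebraically closed extension of $\Q_p$, with valuation ring $\oh$, residue field $k$, and real valuation $v$ normalized by $v(p)=1$. Let $X$ be a smooth projective curve over $\oh$. A finite map $f:Y\to X_K$ of nonsingular curves extends to a stable map $\mathcal Y\to X$. For each component $A$ of $\mathcal Y_k$ which dominates $X_k$, let $e(A)$ be the valuation along $A$ of
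$$f^*\omega_{X/\oh}\to\omega_{\mathcal Y/\oh}.$$
The number $e(A)$ is positive exactly when $A\to X_k$ is inseparable.

Fantechi and Pandharipande [FP] attach a branch divisor to every family of stable maps in characteristic $0$. Applied to $\mathcal Y\to X$, their construction yields a divisor which contains the whole fiber $X_k$ with multiplicity $\sum_A \deg(A)\,e(A)$. This vertical term prevents their branch morphism from extending to characteristic $p$. We determine how often inseparability occurs, and how large it typically is, for every monodromy group and every prime.

Suppose $f$ is Galois with group $G$. The subgroup of $G$ acting trivially on $A$ is a $p$-group, independent of $A$ up to conjugacy. It is the {\em inertia group} of $f$. A smooth $n$-pointed genus $g$ curve over $\oh$ is {\em general} if its special fiber is a geometric generic point of $M_{g,n}\otimes\F_p$. Let $c\subset G$ be a generating set, closed under conjugation and under powers prime to $|G|$. Consider the $G$-covers branched over the markings with local monodromy in $c$, each counted with weight $1/|\Aut|$. Whenever such covers exist, let $\beta_{g,n}$ be the proportion of those over a general curve whose inertia group is {\em not} a Sylow $p$-subgroup of $G$. The main result, Theorem \ref{sylow}, is:
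\begin{equation}\label{main}
\lim_{g+n\to\infty}\beta_{g,n}=0 .
\end{equation}
So the reduction of a typical cover is as inseparable as the group permits. No hypothesis is made on $G$ or on $p$.

A consequence concerns arbitrary curves in characteristic $p$. Let $X_0$ be a nonsingular projective genus $g$ curve over an algebraically closed field of characteristic $p$, and let $\pi_g$ be the genus $g$ surface group. By Grothendieck's specialization theorem [SGA1], the ratio
\begin{equation}\label{ratio}
\frac{|\mathrm{Hom}(\pi_1(X_0),G)|}{|\mathrm{Hom}(\pi_g,G)|}
\end{equation}
is $1$ if $p$ does not divide $|G|$. If $p$ divides $|G|$, we find that (\ref{ratio}) tends to $0$ as $g\to\infty$, uniformly in $X_0$. The same holds for tame branched covers (Corollary \ref{charp}).

Sharper results hold for the simply branched covers of $\proj^1$ counted by the Hurwitz number $H_{g,d}$. Let the $r=2g-2+2d$ branch points be general, and let
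$$d=a_0+a_1p+a_2p^2+\cdots,\qquad 0\le a_i<p .$$
Fix $d$. For all but an exponentially small proportion of the covers, the components of inseparable degree $p^i$ have total separable degree $a_i$, for each $i$ (Theorem \ref{digits}). There is also an exact formula in every genus and degree. The {\em depth} $\max_A e(A)$ of each cover is an integer, and the covers of depth $m$ contribute
\begin{equation}\label{exact}
\frac1{d!}\,\#\Big\{(\tau_1,\ldots,\tau_r)\ :\ \max_i\, v\big(\mathrm{ord}(\tau_1\cdots\tau_i)\big)=m\Big\}
\end{equation}
to $H_{g,d}$. Here the tuples run over the transitive factorizations of the identity of $S_d$ into transpositions. Theorem \ref{depth} proves (\ref{exact}) for double Hurwitz numbers as well.

The reduction of covers has previously been studied mainly under restrictions on a Sylow $p$-subgroup $P$ of $G$. If $P$ is trivial, the reduction is good [SGA1], [Fu]. If $P$ is normal, the covers in characteristic $p$ are governed by Hasse--Witt invariants [Sh], [Bo]. Raynaud [Ra] and Wewers [We] analyzed stable reduction when $P$ has order $p$, and Obus [Ob] treated cyclic $P$. Bouw and Osserman [BO] counted certain four-point covers of degree $p$. Spaces of covers in mixed characteristic were constructed by Abramovich and Oort [AO] via stable maps, and in degree $p$ by Hippold [Hi]. We know of no earlier determination of the typical inertia group, or of the limit of (\ref{ratio}), for arbitrary $G$.

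Our proof does not compute stable models. Inseparability is measured by the radii of convergence of the branches of $f$ (Section \ref{discs}). In Section \ref{maxp}, we prove that these radii, taken over all covers at once, are smallest for the general curve. The inequality is a form of Dwork's transfer principle (see [Ke]) on the moduli space, and it applies to nodal curves. In Section \ref{inertia}, we construct a nodal curve almost all of whose covers are nearly extremal on some component. We also show that nearly extremal covers have Sylow inertia. Hurwitz numbers are treated in Section \ref{hur}.

The convergence in (\ref{main}) is shown to be exponential when $P$ is abelian. For arbitrary $P$, we obtain no rate.

\section{\bf Covers of discs}\label{discs}

\subsection{Radii}
The field $K$ will be enlarged freely. None of the invariants below is affected. Let $D=\{z: v(z)>0\}$ be the open unit disc. Let $E\to D$ be a finite \'etale cover, and let $y\in E$ lie over $0$. Define $T(y)$ to be the least $s\ge0$ such that $E$ has a section through $y$ over $\{v(z)>s\}$. The relation between such radii and wild ramification is studied in [DR], [BB].

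Suppose $E$ is the restriction of a finite \'etale map of affine curves. Let $\sum_j a_{ij}z^j$ be the expansions at $y$ of finitely many generators of the coordinate ring of the source. The section exists exactly where all these series converge. Hence
\begin{equation}\label{taylor}
T(y)=\max\Big(0,\ \max_i\,\limsup_{j\to\infty}\frac{-v(a_{ij})}{j}\Big).
\end{equation}
For the cover $w^a=1+z$, the binomial series gives
\begin{equation}\label{kummer}
T=0\ \text{ if } p\nmid a,\qquad T=v(a)+\frac1{p-1}\ \text{ if } p\mid a .
\end{equation}
The following classical estimate shows that (\ref{kummer}) is extremal.

\begin{lm}\label{bound}
If $E$ is an open disc of degree $a$ over $D$, then $T(y)\le v(a)+\frac1{p-1}$.
\end{lm}
\bpf
Write the map as $z=\sum_{j\ge1}b_jw^j$ in a coordinate centered at $y$. The coefficient $b_a$ is a unit. The derivative has no zeros, so $v(jb_j)\ge v(b_1)$ for all $j$. Therefore
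$$v(b_1)\le v(a),\qquad v(b_j)\ge v(b_1)-v(j)\ge v(b_1)-\frac{j-1}{p-1}.$$
The linear term dominates on $\{v(w)>\frac1{p-1}\}$, which thus maps isomorphically onto $\{v(z)>v(b_1)+\frac1{p-1}\}$.
\epf

Now let $E$ be a $G$-torsor, not necessarily connected. For a subgroup $H\subset G$, let $T_H(y)$ be the value of $T$ at the image of $y$ in $E/H$. Let $I$ be the stabilizer of the component $E^\circ$ containing $y$. The corresponding component of $E/H$ is $E^\circ/(H\cap I)$. Consequently,
\begin{equation}\label{sub}
T_H(y)=T_{H\cap I}(y),\qquad\quad T_H(y)=0\iff I\subset H .
\end{equation}
A {\em weight} is a conjugation invariant function $m$ from the subgroups of $G$ to $\Z_{\ge0}$. The sum
$$\Phi_m(E)=\sum_{H\subset G}m(H)\,T_H(y)$$
does not depend on the choice of $y$.

\subsection{Approximation}
Torsors over $D$ can be approximated by covers of $\proj^1$. A closely related extension theorem is due to Garuti [Ga]. For $p$-groups, there is a short proof.

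\begin{lm}\label{approx}
Let $P$ be a $p$-group, let $E\to D$ be a $P$-torsor, and let $\epsilon>0$ be rational. There is a branched $P$-cover of $\proj^1$ which is isomorphic to $E$ over $D_\epsilon=\{v(z)\ge\epsilon\}$.
\end{lm}
\bpf
Let $F$ be the fraction field of the Tate algebra of $D_\epsilon$. A normal cover of $D_\epsilon$ is determined by its restriction to $F$. So it suffices to show that every homomorphism $\rho:\Gal_F\to P$ is the restriction of a homomorphism $\Gal_{K(z)}\to P$.

Let $P=\Z/p$. By Weierstrass preparation, each element of $F^*$ is a rational function times a unit of the Tate algebra. Units can be approximated by polynomials, and units close to $1$ are $p$th powers. Hence $K(z)^*\to F^*/F^{*p}$ is surjective, and Kummer theory applies.

In general, let $Z\subset P$ be central of order $p$. By induction, $\rho$ modulo $Z$ comes from a homomorphism $\Gal_{K(z)}\to P/Z$. By Tsen's theorem, $H^2(K(z),Z)=0$, so this homomorphism lifts to $P$. On $\Gal_F$, the lift differs from $\rho$ by a character with values in $Z$. The first case allows us to correct the lift.
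\epf

\section{\bf The maximum principle}\label{maxp}

\subsection{Lists of covers}
Let $2g-2+n>0$, and let
$$\Gamma=\Big\{(a_i,b_i,\sigma_j)\in G^{2g}\times c^n\ :\ \prod_i[a_i,b_i]\prod_j\sigma_j=1\Big\}.$$
We always assume $\Gamma$ is nonempty. A nonsingular $n$-pointed genus $g$ curve in characteristic $0$ has a {\em list} $(f_\alpha)_{\alpha\in\Gamma}$ of $G$-covers, well defined up to order. The covers may be disconnected. Each isomorphism class appears $|G|/|\Aut|$ times, so proportions in the list are the weighted proportions of the Introduction. We allow additional markings $x_1,\ldots,x_N$ with trivial monodromy.

The list of a stable curve consists of the admissible covers obtained as limits along a smoothing. Over $\mathbb C$, each component corresponds to a subsurface of the smoothing. The cover $f_\alpha$ over the component is given by restricting the homomorphism $\alpha$ to this subsurface. The description applies over $K$ after a countable algebraically closed field of definition is embedded in $\mathbb C$.

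\begin{lm}\label{family}
Let $\Spec R$ be integral and \'etale over $\overline M_{g,n+N}\otimes\Z_{(p)}$. There is a finite extension $L$ of the fraction field of $R$ with the following property. If $R'$ is the integral closure of $R$ in $L$, there are families $F_\alpha$ of admissible covers over $R'[1/p]$ which form the list at every geometric point. The points of $F_\alpha$ over the markings are given by sections.
\end{lm}
\bpf
The Deligne--Mumford stack of admissible $G$-covers is proper and quasi-finite over $R[1/p]$, see [ACV]. It is finitely covered by a scheme, which is then finite over $R[1/p]$. Lift each cover in the list of the geometric generic fiber to an $L$-point of this scheme. These points extend over $R'[1/p]$ by normality. The reduced preimages of the markings are finite \'etale over the base, and split after $L$ is enlarged.
\epf

\subsection{Generic discs}
Let $X$ be a stable pointed curve over $\oh$. Its generic fiber may be nodal. The residue disc of an additional marking $x$ is an open unit disc centered at $x$, over which every cover $f$ in the list of $X_K$ is a torsor. Let $\Phi_m(f,x)$ be the value of $\Phi_m$ on this torsor.

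If $X$ is smooth over $\oh$, a point $x$ with values in an extension of $K$ is {\em generic} if it reduces to the generic point of $X_k$.

\begin{lm}\label{generic}
Let $X$ be smooth over $\oh$, let $f:Y\to X_K$ be a $G$-cover, and let $x$ be generic.
\begin{enumerate}
\item[(i)] The preimage in $Y/H$ of the residue disc of $x$ is a disjoint union of open discs. The degree of each is the inseparable degree of the corresponding component of the reduction of $Y/H$.
\item[(ii)] The stabilizers of the discs in $Y$ are the inertia groups of $f$.
\item[(iii)] $\Phi_m(f)=\Phi_m(f,x)$ is independent of $x$.
\end{enumerate}
\end{lm}
\bpf
Extend $Y/H\to X_K$ to a stable map. Over the generic point of $X_k$, the map is finite and flat, and its source is smooth over $\oh$. The preimage in (i) is thus the union of the residue discs of the points in the geometric fiber. Their degrees are the multiplicities in that fiber, proving (i). An automorphism which fixes a geometric generic point of a component is trivial on the component, proving (ii).

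For (iii), use the coordinate $z_0-z_0(x)$, where $z_0$ is a fixed rational function \'etale at the generic point of $X_k$. The coefficients in (\ref{taylor}) are then values at $y$ of fixed elements of the function ring of $Y$. Their valuations depend only on the component to which $y$ reduces, and $G$ permutes these components transitively.
\epf

All general curves of type $(g,n)$ induce the same valuation on the function field of the moduli space. Extensions of a valuation to an algebraic closure are conjugate. So, up to order, the inertia groups and the numbers $\Phi_m$ in the list do not depend on the general curve chosen.

\subsection{The inequality}

\begin{pr}\label{maximum}
Let $X$ be a stable genus $g$ curve over $\oh$ with $n$ markings and additional markings $x_1,\ldots,x_N$. Let $(f_\alpha)$ be the list of $X_K$, and let $m_{\alpha i}$ be arbitrary weights. The list $(f'_\alpha)$ of a general $n$-pointed genus $g$ curve can be ordered so that
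\begin{equation}\label{ineq}
\sum_{\alpha,i}\Phi_{m_{\alpha i}}(f_\alpha,x_i)\ \le\ \sum_{\alpha,i}\Phi_{m_{\alpha i}}(f'_\alpha).
\end{equation}
\end{pr}
\bpf
As $\oh$ is strictly henselian, $X$ defines an $\oh$-point of an affine \'etale chart $\Spec R$ of $\overline M_{g,n+N}\otimes\Z_{(p)}$. The chart is smooth over $\Z_{(p)}$. After shrinking it, we may assume $R$ and $R/pR$ are domains. We may also assume each section $x_i$ is cut out by an \'etale coordinate $z_i$ on an affine open set which avoids the nodes and the other markings.

Take $L$, $R'$, and $F_\alpha$ as in Lemma \ref{family}, and extend the $\oh$-point to $b:R'\to\oh$. Let $W$ be the finite set of valuations of $L$ over the prime $pR$, normalized by $w(p)=1$. For nonzero $a\in R'[1/p]$,
\begin{equation}\label{shilov}
v(b(a))\ \ge\ \min_{w\in W}w(a).
\end{equation}
Indeed, write the minimum as $s/t$ with $t>0$. Then $a^t/p^s$ is regular at every height one prime of the normal domain $R'$, and so lies in $R'$.

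Choose a section of $F_\alpha$ over $x_i$. For each $H$, choose generators of the coordinate ring of $F_\alpha/H$ over the affine neighborhood of $x_i$. Their expansions along the section lie in $R'[1/p][[z_i]]$, since the cover is \'etale there. By (\ref{taylor}), these series compute $T_H$ at $b$. They also compute $T_H$ at the point of $R'$ defined by each $w\in W$.

Write the left side of (\ref{ineq}) as a finite sum $\sum_\iota T_\iota(b)$, repeating terms according to their weights and omitting the terms which vanish. Let $\epsilon>0$. For each $\iota$, one of the series has a coefficient $a_\iota$, of large index $j_\iota$, such that
$$\frac{-v(b(a_\iota))}{j_\iota}\ge T_\iota(b)-\epsilon,\qquad
\frac{-w(a_\iota)}{j_\iota}\le T_\iota(w)+\epsilon\quad\text{for all } w\in W .$$
In fact, the first condition holds for infinitely many indices, and the second for all large indices. Let $J=\prod_\iota j_\iota$. Apply (\ref{shilov}) to $\prod_\iota a_\iota^{J/j_\iota}$, and let $\epsilon\to0$. We obtain
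$$\sum_\iota T_\iota(b)\le\max_{w\in W}\sum_\iota T_\iota(w).$$

Choose $w$ attaining the maximum. The special fiber of the curve at $w$ is generic in $M_{g,n+N}\otimes\F_p$. So the underlying $n$-pointed curve is general, and each $x_i$ is generic over the completed algebraic closure of its field of moduli. Let $f'_\alpha$ be the fiber of $F_\alpha$ at $w$. The omitted terms are nonnegative at $w$, and Lemma \ref{generic}(iii) gives (\ref{ineq}).
\epf

On the left side of (\ref{ineq}), each cover may be tested at points selected for that cover. On the right side, the choice of point has disappeared. We will use this freedom twice in the next section.

\section{\bf Inertia groups}\label{inertia}

\subsection{Extremal covers}
A {\em cluster} $(f,x)$ is a Galois cover $f$ of $\proj^1_K$ together with distinct markings $q_0,\ldots,q_h,x$, where $h\ge3$ and $f$ is branched only over $q_1,\ldots,q_h$. The number $\Phi_m(f,x)$ is computed in the stable model of the pointed line. The residue disc of $x$ is then the largest open disc about $x$ containing no $q_i$.

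Let $P$ be a $p$-group and $m$ a weight for $P$. Define
$$U_m=\sup_E\Phi_m(E),$$
where $E$ runs over all $P$-torsors over $D$, for all fields $K$.

\begin{lm}\label{additive}
\begin{enumerate}
\item[(i)] $U_m$ is the supremum of $\Phi_m(f,x)$ over clusters with group $P$.
\item[(ii)] $U_m$ is finite, and $U_{m+m'}=U_m+U_{m'}$.
\item[(iii)] If $P$ is abelian, $U_m$ is attained by a cluster.
\end{enumerate}
\end{lm}
\bpf
Given $E$, take the cover of Lemma \ref{approx} with $x=0$ and all $q_i$ outside $D_\epsilon$. The residue disc of $x$ contains $\{v(z)>\epsilon\}$. So each $T_H$ drops by at most $\epsilon$, proving (i).

Next, take clusters $(f_i,x_i)$ and weights $m_i$ for $1\le i\le N$. Attach the clusters along their points $q_0$ to a line with two further markings. Together with the trivial cover of that line, the $f_i$ form one cover in the list of the resulting stable curve, for $G=c=P$. Apply Proposition \ref{maximum} with zero weights on all other covers. We obtain a $P$-cover $f'$ of a general pointed line satisfying
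\begin{equation}\label{join}
\sum_i\Phi_{m_i}(f_i,x_i)\le\Phi_{m_1+\cdots+m_N}(f').
\end{equation}
The case $N=1$ shows that $U_m$ is also the supremum of $\Phi_m(f')$ over such $f'$. It is finite by Lemmas \ref{bound} and \ref{generic}. The case $N=2$ gives $U_m+U_{m'}\le U_{m+m'}$. The opposite inequality is clear.

Let $P$ be abelian, let $Q$ be a proper subgroup, and let $p^s$ be the exponent of $P/Q$. The quotient of $f'$ by $Q$ is a fiber product of cyclic covers of degree at most $p^s$. By Lemmas \ref{bound} and \ref{generic}, $T_Q\le s+\frac1{p-1}$. Choose $\sigma\in P$ with image of order $p^s$ in $P/Q$. By (\ref{kummer}), the cluster induced from the $\langle\sigma\rangle$-cover $w^{\mathrm{ord}(\sigma)}=1+z$ attains the bound. Apply (\ref{join}) to these clusters, taking $m(Q)$ copies for each $Q$. Then $\Phi_m(f')=U_m$. With two independent generic points $q_0$ and $x$ added, $f'$ is the required cluster.
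\epf

\subsection{Degenerations}
We return to an arbitrary group $G$ generated by $c$.

\begin{lm}\label{degen}
Let $(f,x)$ be a cluster with group $G$. There is a constant $\theta<1$ such that, for large $g+n$, there is a stable $n$-pointed genus $g$ curve over $\oh$ with additional markings $x_1,\ldots,x_N$ and the following property. For all $\alpha\in\Gamma$ outside a subset of proportion at most $\theta^{g+n}$, some $i$ satisfies
$$\Phi_m(f_\alpha,x_i)=\Phi_m(f,x)\quad\text{for all weights } m.$$
\end{lm}
\bpf
We first enlarge the cluster to a nodal curve $Z$.

Suppose $n\ge g$. Write the monodromy at each of $q_1,\ldots,q_h$ as a product of at least two elements of $c$. Attach there a rational tail with one marking for each factor. The curve $Z$ has $\ell$ new markings, and the factors form a tuple $\mathbf b\in c^\ell$ with product $1$. Let $N=\lfloor n/\ell\rfloor$.

Suppose $g>n$. Attach a second line to the cluster along all of $q_1,\ldots,q_h$. The curve $Z$ has genus $h-1$, and its smoothing is the double of a sphere with $h$ holes. The folding map extends the monodromy of $f$ to the double. On standard generators, the extension is a tuple $\mathbf b\in G^\ell$, where $\ell=2h-2$. Let $N=\lfloor g/(h-1)\rfloor$.

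In either case, attach $N$ copies of $Z$ along $q_0$ to a curve carrying the remaining genus and markings. Take the stable model over $\oh$, and let $x_i$ be the $i$th copy of $x$. Standard generators of the fundamental group of a smoothing can be chosen so that the copies of $Z$ correspond to $N$ disjoint blocks of $\ell$ entries of $\alpha$. If the $i$th block is $\mathbf b$, then $f_\alpha$ restricts to $f$ on the $i$th copy of the cluster.

The proportion of tuples in $G^{2g}\times c^n$ with no block equal to $\mathbf b$ is at most $(1-|G|^{-\ell})^N$, and $N$ is at least a constant multiple of $g+n$. It remains to bound the density of $\Gamma$ from below. By the Frobenius formula,
\begin{equation}\label{frob}
\frac{|\Gamma|}{|G|^{2g}|c|^n}=\frac1{|G|}\sum_\chi\chi(1)^{2-2g}\,\omega_\chi^{\,n},
\end{equation}
where $\omega_\chi$ is the mean of $\chi/\chi(1)$ on $c$. If $\chi(1)>1$, then $|\omega_\chi|<1$ since $c$ generates $G$. Such terms tend to $0$ as $g+n\to\infty$. The linear characters contribute a fixed positive multiple of the probability that a product of $n$ random elements of $c$ lies in $[G,G]$. This probability is nonzero since $\Gamma$ is nonempty. The nonzero return probabilities of a random walk on a finite abelian group are bounded away from $0$. Hence so is (\ref{frob}).
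\epf

The lower bound for (\ref{frob}) also shows that the tuples lying in proper subgroups form an exponentially small part of $\Gamma$. Our asymptotic statements are therefore the same for connected covers as for all covers.

\subsection{Sylow subgroups}
Let $P\neq1$ be a Sylow $p$-subgroup of $G$. Let $\Phi=\sum_{H\subset G}T_H$ be the function associated to the constant weight $1$. Define a weight for $P$ by
$$m(Q)=\#\{H\subset G:H\cap P=Q\}\ \ge1,$$
and let $U=U_m$. By (\ref{sub}), the $G$-torsor induced from a $P$-torsor $E$ has $\Phi=\Phi_m(E)$.

Let $f'$ be a $G$-cover of a general curve, and choose an inertia group $I\subset P$. By Lemma \ref{generic}, the restriction of $f'$ to a generic disc is induced from a $P$-torsor $E$ having a component with stabilizer $I$. Hence
\begin{equation}\label{upper}
\Phi(f')\le U .
\end{equation}

Suppose $I\ne P$. Then $I$ lies in a normal subgroup $Q\subset P$ of index $p$. Write $m=\delta_Q+m'$, where $\delta_Q$ is the indicator of $Q$. Both summands are weights. The Kummer torsor attached to an element of $P\setminus Q$ shows $U_{\delta_Q}\ge\frac p{p-1}>1$. On the other hand, $T_Q$ vanishes on $E$ by (\ref{sub}). The additivity in Lemma \ref{additive} now gives a uniform gap:
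\begin{equation}\label{gap}
\Phi(f')=\Phi_{m'}(E)\le U_{m'}=U-U_{\delta_Q}\le U-1 .
\end{equation}
By (\ref{upper}) and (\ref{gap}), the mean of $\Phi$ over the list of a general curve is at most $U-\beta_{g,n}$.

Let $0<\epsilon<1$. By Lemma \ref{additive}, there is a cluster with group $P$ whose induced $G$-cover has $\Phi\ge U-\epsilon$. Form the stable curve of Lemma \ref{degen}. For each nonexceptional $\alpha$, select an index $i$ as in the lemma and let $m_{\alpha i}=1$. Set all other weights to $0$. By Proposition \ref{maximum}, the mean of $\Phi$ over the list of a general curve is at least $(1-\theta^{g+n})(U-\epsilon)$. Comparing the two estimates,
$$\beta_{g,n}\le\epsilon+U\theta^{g+n}$$
for large $g+n$, where $\theta<1$ depends on $\epsilon$. If $P$ is abelian, Lemma \ref{additive}(iii) permits $\epsilon=0$. The case $P=1$ is trivial, so we have established:

\begin{tm}\label{sylow}
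Let $G$ be a finite group and $p$ a prime. Among the $G$-covers of a general $n$-pointed genus $g$ curve with local monodromy in $c$, the proportion whose inertia group is a Sylow $p$-subgroup tends to $1$ as $g+n\to\infty$. The convergence is exponential if the Sylow $p$-subgroups are abelian.
\end{tm}

\begin{cor}\label{charp}
Let $p$ divide $|G|$. Let $X_0$ be any nonsingular $n$-pointed genus $g$ curve over an algebraically closed field of characteristic $p$. The weighted number of tame $G$-covers of $X_0$ with local monodromy in $c$ is at most $\beta_{g,n}$ times the number in characteristic $0$. The ratio therefore tends to $0$ as $g+n\to\infty$, uniformly in $X_0$.
\end{cor}
\bpf
The universal deformation of $X_0$ is defined over a power series ring over the Witt vectors. The $p$-adic valuation of this ring defines a general curve. Tame covers extend uniquely over the deformation, and the specialization map of tame fundamental groups is surjective ([SGA1], XIII). Distinct covers of $X_0$ thus yield distinct covers of the general curve, with the same automorphism groups. These covers have trivial inertia, which is not a Sylow subgroup.
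\epf

\section{\bf Hurwitz numbers}\label{hur}

\subsection{The typical reduction}
Let $G=S_d$ with $d\ge2$, let $c$ be the class of transpositions, and let the base be a general $r$-pointed line. We identify $S_d$-covers with covers of degree $d$. The {\em type} of a cover is the partition of $d$ formed by the degrees of the discs over a generic disc. By Lemma \ref{generic}, the parts are powers of $p$. The number of parts $p^i$ is the total separable degree of the components of inseparable degree $p^i$. Let $\lambda$ be the partition with $a_i$ parts equal to $p^i$, where $d=\sum a_ip^i$ is the base $p$ expansion.

Let $m(H)$ be the number of sheets with stabilizer $H$, so that $\Phi_m$ is the sum of $T$ over the $d$ sheets. Set
$$\phi(1)=0,\qquad\phi(p^i)=p^i\Big(i+\frac1{p-1}\Big)\quad(i>0),$$
and extend $\phi$ additively to partitions. By Lemma \ref{bound}, a cover of type $\kappa$ has $\Phi_m\le\phi(\kappa)$. Since $\phi(p^{i+1})>p\,\phi(p^i)$, merging $p$ equal parts increases $\phi$. Hence $\lambda$ is the unique maximizer of $\phi$.

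Consider the chain of three-pointed lines whose markings occur in the order
$$t_1,\,x_1,\,t_2,\,x_2,\,\ldots,\,x_{r-1},\,t_r,$$
where the $t_i$ are the branch points. Let $\alpha=(\tau_1,\ldots,\tau_r)$. Over the line containing $x_i$, the cover $f_\alpha$ is a union of power maps, one for each cycle of $\tau_1\cdots\tau_i$. If this product has cycle type $\lambda$, then $\Phi_m(f_\alpha,x_i)=\phi(\lambda)$ by (\ref{kummer}).

For each $\alpha$ admitting such an index, select one, and apply Proposition \ref{maximum} with weight $m$ at the selected pairs. Each corresponding term on the right of (\ref{ineq}) is at most $\phi(\lambda)$. So each equals $\phi(\lambda)$, and comes from a cover of type $\lambda$.

A random walk by transpositions has probability bounded away from $0$ of meeting the class $\lambda$ in any $d$ consecutive steps, whatever its past. By the lower bound for (\ref{frob}), the tuples which avoid $\lambda$ form an exponentially small part of $\Gamma$. We obtain:

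\begin{tm}\label{digits}
The weighted number of simple degree $d$ covers of type $\lambda$ of a general $r$-pointed line, connected or not, is at least $1/d!$ times the number of factorizations $\tau_1\cdots\tau_r=1$ into transpositions with a partial product $\tau_1\cdots\tau_i$, $0<i<r$, of cycle type $\lambda$. In particular, for fixed $d$, the connected covers of other types contribute an exponentially small proportion of $H_{g,d}$.
\end{tm}

\subsection{Logarithmic differentials}
Let $f$ be a nonconstant rational function on a nonsingular connected projective curve $C$ over $K$. Assume $\omega=df/f$ has a zero. Then $C$, marked by the zeros and poles of $f$, is stable. Let $\Sigma\subset C^{an}$ be the skeleton of its stable model, including an infinite leg for each marking (see [BPR]). The complement of $\Sigma$ and the markings is a union of open discs. On each disc, $f$ is a unit and so has constant valuation.

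For $\eta\in\Sigma$, let $u(\eta)$ be the valuation of $\omega$ at $\eta$. At a point of type $2$, it is measured against a generator of the dualizing sheaf along the corresponding component $C_\eta$ of a semistable model. Over the path from $0$ to $\infty$, $u$ is the different function of Cohen, Temkin, and Trushin [CTT], written additively.

An edge or leg corresponds to an annulus with coordinate $w$. There
$$\omega=\sum_jb_jw^j\,\frac{dw}w,\qquad u=\min_j\big(v(b_j)+j\,v(w)\big).$$
The residue $b_0$ is an {\em integer}: it is the slope of $v(f)$ on the edge. Wherever $u$ is constant on a segment, $b_0\ne0$ and $u=v(b_0)$. In particular, this holds near the end of each leg.

Let $\eta\in\Sigma$ be of type $2$, with genus $g(\eta)$, and let $s_1,\ldots,s_l$ be the outgoing slopes of $u$. The reduction of $\omega$, suitably scaled, is a rational differential on $C_\eta$ of order $s_i-1$ in the $i$th direction. Its remaining zeros are the reductions of the zeros of $\omega$ which retract to $\eta$. The number of these is therefore
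\begin{equation}\label{rh}
z(\eta)=2g(\eta)-2+\sum_{i=1}^l(1-s_i).
\end{equation}

\begin{lm}\label{integer}
Suppose the zeros of $\omega$ are simple, and the values $t_1,\ldots,t_r$ of $f$ at these zeros have distinct valuations. Let $\zeta_i$ be the Gauss point of the circle $\{v(z)=v(t_i)\}$. Then the maximum of $u$ on $\bigcup_if^{-1}(\zeta_i)$ equals its maximum on $\Sigma$. This maximum is $v(b)$ for a nonzero slope $b$ of $v(f)$, and hence is an integer.
\end{lm}
\bpf
The discs complementary to $\Sigma$ map to discs in $\mathbb G_m$. So $f^{-1}(\zeta_i)\subset\Sigma$. Two zeros of $\omega$ retracting to the same point would have critical values of equal valuation. So $z(\eta)\le1$ everywhere.

Since $u$ is eventually constant on the legs, it attains its maximum $M$ at a point $\eta$ of type $2$. We have $l\ge1$, and $l\ge2$ if $g(\eta)=0$. If all slopes at $\eta$ were negative, (\ref{rh}) would give
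$$z(\eta)\ge2g(\eta)-2+2l\ge2 .$$
Hence $u=M$ on a segment of some edge or leg, and $M=v(b)$ for the slope $b\neq0$ of $v(f)$ there.

Follow this edge toward a vertex of $\Sigma$ for as long as $u=M$, stopping at a point $\eta'$ no later than the vertex. If $\eta'$ is interior to the edge, one slope there is $0$ and the other is negative. If $\eta'$ is the vertex, all slopes are nonpositive and $2g(\eta')-2+l>0$. In both cases, (\ref{rh}) gives $z(\eta')\ge1$. So $v(f)=v(t_i)$ at $\eta'$ for some $i$. Since $b\ne0$, the edge maps into the path from $0$ to $\infty$. Thus $f(\eta')=\zeta_i$.
\epf

\subsection{The exact count}
Let $\mu,\nu$ be partitions of $d$, and let $r\ge1$. Consider connected covers of $\proj^1$ with profiles $\mu$ over $0$ and $\nu$ over $\infty$, and simple branching over $t_1,\ldots,t_r$. Their list is indexed by the set $\Gamma(\mu,\nu,r)$ of transitive tuples $(\sigma_0,\tau_1,\ldots,\tau_r)$ with the following properties. The $\tau_i$ are transpositions, and the sequence $\sigma_i=\sigma_0\tau_1\cdots\tau_i$ begins with cycle type $\mu$ and ends with cycle type $\nu$. We connect the general line to the chain degeneration used in [CJM].

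Add markings $x_1,\ldots,x_r$ with trivial monodromy, and use coordinates
$$t_r=1,\qquad t_i=q_it_{i+1}\quad(i<r),\qquad x_i=\xi_it_i .$$
Deleting the loci where markings collide from $\Spec\Z_{(p)}[q_i,\xi_i^{\pm1}]$ gives a chart $\Spec R$ of $\overline M_{0,2r+2}$. The line breaks between $t_i$ and $t_{i+1}$ when $q_i=0$. For $s\in[0,\infty]$, define
$$v_s\Big(\sum b_{IJ}\,q^I\xi^J\Big)=\min\big(v(b_{IJ})+s|I|\big).$$
At $s=\infty$, only the terms with $I=0$ are retained. The equations of the collision loci have valuation $0$ for all $s$. So $s\mapsto v_s$ is a continuous path in the Berkovich space of $R\otimes\Q_p$.

The proof of Lemma \ref{family} provides $R'$ and families $F_\alpha$ of degree $d$ admissible covers. Let $y$ be a section of $F_\alpha$ over some $x_i$. Mark the source by $y$ and by the fibers over $0,\infty,t_1,\ldots,t_r$. The result is a family of stable curves. The moduli stack of stable pointed curves is proper over $\Z$, and the cotangent line at $y$ is a line bundle on it. This integral structure gives a continuous metric on the cotangent line over the Berkovich space of $R'\otimes\Q_p$. The differential $df/f$ is a nowhere vanishing section of the line. Its valuation $\rho_y$ is therefore a continuous real function. So is
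$$M_\alpha=\max_y\rho_y,$$
where $y$ runs over the sections of $F_\alpha$ over all $x_i$.

We evaluate $M_\alpha$ at a point over $v_s$. The cover is defined over the completed algebraic closure $K_0$ of the field generated by the $q_i$. The residues of the $\xi_i$ are transcendental over the residue field of $K_0$. So $y$ is a generic point of $C_\eta$ for some $\eta$ over $\zeta_i$, and every such $\eta$ occurs. Since $\eta$ lies on the skeleton, the generic residue disc of $y$ is the largest open disc about $y$ containing no other marking. Hence $\rho_y=u(\eta)$. There are three cases.
\begin{enumerate}
\item[(i)] If $s=0$, the pointed line is general and all $\zeta_i$ coincide with its Gauss point. Then $M_\alpha$ is the depth $\max_Ae(A)$.
\item[(ii)] If $0<s<\infty$, the $t_i$ have distinct valuations. By Lemma \ref{integer}, $M_\alpha$ is an integer.
\item[(iii)] If $s=\infty$, the target is a chain of $r$ lines. Over the $i$th line, the cover has the profiles of $\sigma_{i-1}$ and $\sigma_i$ at the two ends. All its components but one are power maps $w\mapsto w^b$, on which $u=v(b)$. The remaining component is rational, and its skeleton consists of three legs. The slopes of $v(f)$ on these are, up to sign, the lengths of the three cycles involved in the cut or join by $\tau_i$. By Lemma \ref{integer} and the values of $u$ at the ends of the legs, this component contributes the largest valuation of the three lengths. After reordering the list,
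$$M_\alpha=\max_{0\le i\le r}v(\mathrm{ord}\,\sigma_i).$$
\end{enumerate}

The unordered collection $(M_\alpha)$ depends only on $s$, since the $F_\alpha$ form the whole list at each point. The preimage of the path is compact, as $R'$ is finite over $R$. So the unordered collection varies continuously with $s\in[0,\infty]$. By (ii), it is constant. Comparing (i) and (iii), we conclude:

\begin{tm}\label{depth}
Let $p$ be any prime, and let $(\proj^1,0,\infty,t_1,\ldots,t_r)$ be general. Every connected cover $f$ with profiles $\mu,\nu$ over $0,\infty$ and simple branching over the $t_i$ has integral depth. For each integer $m\ge0$,
$$\sum_{\mathrm{depth}(f)=m}\frac1{|\Aut(f)|}=\frac1{d!}\,\#\Big\{\alpha\in\Gamma(\mu,\nu,r):\max_{0\le i\le r}v(\mathrm{ord}\,\sigma_i)=m\Big\}.$$
\end{tm}

Formula (\ref{exact}) is the case $\mu=\nu=(1^d)$. As a check, take $d=p=3$ and $r=2g+4$. The tuples with $m=0$ are the transitive ones with $\tau_{2i-1}=\tau_{2i}$ for all $i$. They contribute
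$$\frac{3^{g+2}-3}6=\frac{3^{g+1}-1}2 .$$
This is the number of connected \'etale cyclic triple covers of an ordinary hyperelliptic curve of genus $g+1$ in characteristic $3$, as the discriminant double cover predicts.

\end{document}
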